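# A uniform bound for the length of Melnikov functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a polynomial Hamiltonian $F$ and a cycle $\gamma$. We prove that the first nonzero Melnikov function of every polynomial deformation of $dF=0$ is a combination of iterated integrals of bounded length, and satisfies a Fuchsian equation of bounded order. The bounds do not depend on the deformation, and for real ovals they depend only on $\deg F$. This answers a question of Gavrilov and disproves a conjecture of Mardešić, Novikov, Ortiz-Bobadilla and Pontigo-Herrera. We deduce a bound $C(F)\,n\mu$ for the number of zeros of a first nonzero Melnikov function of order $\mu$ under perturbations of degree $n$.

## 1. The problem and the results

Let $F\in\mathbb C[x,y]$ be nonconstant. Off a finite set of values, $F$ is a locally trivial fibration with smooth fibres; call these fibres *typical*. Let $\gamma$ be a loop in a typical fibre $F^{-1}(t_0)$. Consider a deformation
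$$dF+\sum_{i\ge1}\varepsilon^i\eta_i=0,\tag{1}$$
where the $\eta_i$ are polynomial one-forms of arbitrary degrees. On a transversal parametrized by $t=F$, the return map along $\gamma$ is
$$P_\gamma(t)=t+\sum_{j\ge\mu}\varepsilon^jM_j(t),\qquad M_\mu\not\equiv0 .$$
We always assume $P_\gamma\neq\mathrm{id}$. The function $M_\mu$ does not depend on the transversal. Its zeros bound the number of limit cycles born from a compact part of a period annulus.

Choose linear coordinates in which $F$ is monic in $y$, up to a constant factor. Base $\gamma$ at a point $p_0=(x_0,y_0)$ such that $x_0$ is not a branch value of the projection of the fibre to the $x$-axis. Our transversal is the line $\Lambda=\{x=x_0\}$.

The group $\pi=\pi_1(F^{-1}(t_0),p_0)$ is free, of rank $r$ say. Fix polynomial forms $\omega_1,\dots,\omega_r$ giving a basis of $H^1$ of the component containing $p_0$. For a word $I=i_1\dots i_k$, write $\int\omega_I$ for the iterated integral $\int\omega_{i_1}\cdots\omega_{i_k}$, of length $|I|=k$. As in [MNOP1], the *length* of $M_j$ is the least length needed to represent it as a combination of iterated integrals along $\gamma(t)$.

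### What was known

* For generic $F$, the function $M_\mu$ is an Abelian integral (Ilyashenko, Françoise; see [MNOP1]). This fails in general [GI].
* Gavrilov [G] proved that $M_\mu$ has length at most $\mu$ and satisfies a Fuchsian equation of order at most $r^\mu$. He asked whether this order is bounded uniformly in $\mu$. Gavrilov and Iliev [GI] gave a sufficient topological condition.
* In [MNOP1] the length is bounded by the *orbit depth* of $(F,\gamma)$, and this bound is conjectured to be optimal.
* In [MNOP2] the orbit depth is shown to be infinite for $F=(x^2-1)(y^2-1)$. The authors construct a deformation of length 3 and conjecture that arbitrarily large lengths occur.
* The strongest general result I know of is [MNOP3]. For each $k$ there is an $n(k)$ such that $M_1\equiv\dots\equiv M_{n(k)}\equiv0$ forces each $M_j$ to have orbit length at most $j-k$. That theorem does not estimate $n(k)$, so it does not bound the length of $M_\mu$.

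### What is new

**Theorem A.** *For every $(F,\gamma)$ there is an integer $\ell$ such that, for every deformation (1) and every $j\ge\mu$,*
$$M_j(t)=\sum_{1\le|I|\le \ell+j-\mu}b_I\int_{\gamma(t)}\omega_I ,$$
*where the $b_I$ are rational functions of the base point on $\Lambda$. Moreover:*

1. *$M_\mu$ has length at most $\ell$. If the typical fibre is connected, its coefficients $b_I$ can be taken rational in $t$.*
2. *$M_\mu$ satisfies a Fuchsian equation of order at most $c(r+\dots+r^\ell)$, where $c$ is the number of components of the typical fibre.*
3. *If $F$ is real and $\gamma$ is a real oval, these bounds can be chosen to depend only on $\deg F$.*

In particular, $n(k)=k+\ell-1$ suffices in the implication quoted from [MNOP3].

**Theorem B.** *Let $\{\gamma(t)\}_{t\in E}$ be a period annulus of a real polynomial $F$. There is a constant $C$ such that, for every $n\ge1$ and every real deformation (1) with all $\deg\eta_i\le n$, the function $M_\mu$ has at most $Cn\mu$ zeros in $E$, counted with multiplicity.*

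For Abelian integrals, linearity in the degree is the Petrov–Khovanskii theorem, made explicit in [BD]. For arbitrary $F$ and $\mu$, the known explicit bound is triply exponential in $\mu$ [BN]. The recently announced uniform bound for limit cycles [OAI] is ineffective and gives no growth rate in the degree.

**Theorem C.** *For $F=(x^2-1)(y^2-1)$ and the oval around the origin, $M_\mu$ always has length at most 3. This is sharp.*

The main tool is a valuative strengthening of the Ritt–Raudenbush basis theorem. Let $K$ be a differential field of characteristic zero. Put $V=K[[\varepsilon]]$, with coefficientwise derivation and $\varepsilon$-adic valuation $v$. Write $\mathbb Q\{Y\}$ for the ring of differential polynomials.

**Theorem D.** *Every set $\mathcal S\subset\mathbb Q\{Y_1,\dots,Y_r\}[[\varepsilon]]$ has a finite subset $\mathcal S_0$ such that*
$$\min_{P\in\mathcal S}v(P(u))=\min_{P\in\mathcal S_0}v(P(u))\qquad\text{for all }u\in V^r .$$

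The constants $\ell$ and $C$ are not effective, and we do not bound $\mu$.

### The method

The strategy resembles that of Panazzolo, Resman and Teyssier [PRT]. They replace a ramified return map $f$ by the group generated by its functional variations, such as $[\tau,f]$ with $\tau$ the deck transformation. These variations are holonomies. A property special to groups of maps *in one variable*, formal rigidity in their case, then gives the theorem about $f$.

We likewise pass from $P_\gamma$ to the group generated by $P_\gamma$, its iterated variations and their conjugates. This is the holonomy image of the orbit group of [GI]. The orbit depth sees only the abstract group and forgets that it acts in one variable. We show that one-variable actions satisfy a uniform Artin–Rees inequality (Proposition 6). The idea of applying differential algebra to the universal holonomy comes from [MNOP3].

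## 2. Proof of Theorem D

The proof combines Weierstrass division with Hironaka's reduction of order by maximal contact, in the style of [DD]. It also uses a differential Hensel lemma as in [S]. The notation of this section is independent of §1.

By adjoining solutions, we may assume that every nonzero linear differential operator over $K$ is surjective on $K$. Note that $v(f')\ge v(f)$ for $f\in V$.

### 2.1 Rings of sequences

We work with sequences $f=(f_N)\in V^{\mathbb N}$, with termwise operations. Statements such as $v(f)>0$ refer to all $N$. The sequence of constant terms is $\bar f\in K^{\mathbb N}$. We will pass to subsequences finitely many times, restricting all objects accordingly.

For a set $E$ of sequences, let $E^\bullet$ consist of all derivatives of order $\ge0$ of its members. Define the ring
$$[E]=\Big\{\sum_{j\ge0}\varepsilon^jp_j:\ p_j\in\mathbb Q[E]\Big\}.$$
It is closed under all sums $\sum\varepsilon^jf_j$. Define two classes of rings.

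* $\mathcal A_r$ consists of the rings $[\kappa^\bullet,x,y^\bullet]$ that are closed under differentiation. Here $\kappa$ is a finite tuple in $K^{\mathbb N}$, $x$ is a finite tuple in $V^{\mathbb N}$, and $y$ is a tuple of at most $r$ elements of $V^{\mathbb N}$.
* $\mathcal B_0$ consists of the rings $[\kappa^\bullet]$. For $r\ge1$, $\mathcal B_r$ consists of the rings $[A,w^\bullet]$ with $A\in\mathcal A_{r-1}$ and $w\in V^{\mathbb N}$.

Thus $\mathcal A_{r-1}\subset\mathcal B_r\subset\mathcal A_r$. We will prove that each of these classes $\mathcal C$ has the following property.

> **(P)** If $A\in\mathcal C$ and $\emptyset\ne S\subset A$, then after passing to a subsequence there are $f\in S$ and $A_1\in\mathcal C$ with $A\subset A_1$ and $S\subset fA_1$.

Property (P) for $\mathcal A_r$ implies Theorem D. Indeed, if the theorem fails, we can choose $P_N\in\mathcal S$ and $u_N\in V^r$ with
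$$v(P_N(u_N))<v(P_i(u_N))\quad\text{for all }i<N .$$
Apply (P) to $\{P_i(u)\}_i\subset[u^\bullet]$. We get one index $i$ with $v(P_N(u_N))\ge v(P_i(u_N))$ for infinitely many $N$, a contradiction.

**Lemma 1.** *Each $A\in\mathcal C$ lies in some $A_1\in\mathcal C$ such that $\bar f\in A_1$ and $f-\bar f\in\varepsilon A_1$ for all $f\in A$. Finitely many given elements of $A$ of valuation $0$ can be made invertible in $A_1$.*

*Proof.* For $A=[\kappa^\bullet,x,y^\bullet]$, write $x=\bar x+\varepsilon x_1$ and $y=\bar y+\varepsilon y_1$. Put
$$A_1=[\kappa^\bullet,\bar x^\bullet,\bar y^\bullet,x_1,y_1^\bullet].$$
Substitution gives the assertions about $\bar f$. Since $x'\in A$, we have $x_1'=(x'-\overline{x'})/\varepsilon\in A_1$. Hence $A_1\in\mathcal A_r$.

For $[A,w^\bullet]\in\mathcal B_r$, use $[A_1,\bar w^\bullet,w_1^\bullet]$ with $w=\bar w+\varepsilon w_1$. For $\mathcal B_0$ no change is needed.

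If $v(f)=0$, add $1/\bar f$ to $\kappa$. Then $f=\bar f(1+\varepsilon g)$ is invertible by the geometric series. ∎

Let $X$ be a finite or countable list of indeterminates. Let $A\langle X\rangle$ be the ring of series $\sum_j\varepsilon^jp_j(X)$ with $p_j\in A[X]$. Equivalently, these are the series $\sum a_\alpha X^\alpha$ over $A$ such that, for each $k$, all but finitely many $a_\alpha$ lie in $\varepsilon^kA$. The values of these series at $X=x$ are exactly the elements of $[A,x]$.

**Lemma 2.** *Suppose $\mathcal C$ has (P), $A\in\mathcal C$, and $\emptyset\ne\mathcal S\subset A\langle X\rangle$. After passing to a subsequence, either $\mathcal S=\{0\}$, or some member of $\mathcal S$ has a nowhere zero coefficient $f$ such that $f^{-1}\mathcal S\subset A_1\langle X\rangle$, with $A\subset A_1\in\mathcal C$.*

*Proof.* Let $S$ be the set of all coefficients. By (P), $S\subset fA_1$ with $f\in S$. On a subsequence, $f$ is identically zero or nowhere zero. In the second case we must check that the divided coefficients still tend to zero.

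Apply (P) again, to
$$\tilde S=\{b\in A:\varepsilon^kb\in S\text{ for some }k\ge0\}.$$
After enlarging $A_1$, we have $\tilde S\subset gA_1$, where $\varepsilon^cg\in S\subset fA_1$ for some $c$. So for $k\ge c$,
$$S\cap\varepsilon^kA\subset\varepsilon^kgA_1\subset\varepsilon^{k-c}fA_1 .\qquad∎$$

### 2.2 The class $\mathcal B_0$ has (P)

Let $A=[\kappa^\bullet]$. The Ritt–Raudenbush theorem [K] says that radical differential ideals of $\mathbb Q\{Z_1,\dots,Z_m\}$ satisfy the ascending chain condition. Choose a subsequence for which the ideal $\mathfrak p$ of differential polynomials vanishing at all $\kappa_N$ is maximal among all subsequences. Then each polynomial outside $\mathfrak p$ vanishes at only finitely many $\kappa_N$.

Write the elements of $S$ as $\sum\varepsilon^jp_j(\kappa)$. If all the $p_j$ lie in $\mathfrak p$, then $S=\{0\}$. Otherwise let $\nu$ be the least index such that $p_\nu\notin\mathfrak p$ for some $f\in S$. Then $S\subset\varepsilon^\nu A$. After discarding finitely many $N$, we have $v(f)=\nu$. Invert $f/\varepsilon^\nu$ by Lemma 1.

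### 2.3 If $\mathcal B_r$ has (P), so does $\mathcal A_r$

**Lemma 3.** *Assume $\mathcal B_r$ has (P). Let $B\in\mathcal B_r$ and $\mathcal S\subset B\langle X_1,\dots,X_n\rangle^m$. After passing to a subsequence and enlarging $B$ within $\mathcal B_r$, the module generated by $\mathcal S$ is finitely generated.*

*Proof.* Use induction on $n$. For fixed $n$ it suffices to treat $m=1$. Indeed, that case gives finitely many members of $\mathcal S$ whose first coordinates generate all the first coordinates. Subtracting combinations of them reduces $m$. For $n=0$ and $m=1$, use (P).

Let $n\ge1$ and $m=1$. By Lemma 2 we may assume that some $P\in\mathcal S$ has a coefficient equal to 1. By Lemma 1, we can write $P=\bar P+\varepsilon P_1$, where $\bar P$ is a polynomial with coefficients in $B\cap K^{\mathbb N}$ and $P_1\in B\langle X\rangle$.

On a subsequence, each coefficient of $\bar P$ is identically zero or nowhere zero. Invert those of the second kind. After a substitution $X_i\mapsto X_i+X_n^{e_i}$ for $i<n$, the polynomial $\bar P$ is a unit times a monic polynomial in $X_n$, of degree $e$ say.

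Euclidean division by $\bar P$, iterated in powers of $\varepsilon$, writes every $Q\in\mathcal S$ as
$$Q=GP+\sum_{i<e}R_iX_n^i,\qquad R_i\in B\langle X_1,\dots,X_{n-1}\rangle .$$
Apply the induction hypothesis to the set of vectors $(R_i)_{i<e}$. ∎

Now let $S\subset A=[\kappa^\bullet,x,y^\bullet]\in\mathcal A_r$. Then $A=[B,x]$ with $B=[\kappa^\bullet,y^\bullet]\in\mathcal B_r$. Represent the elements of $S^\bullet$ by series in $B\langle X\rangle$ and apply Lemma 3.

We obtain $A_1=[B_1,x]$ and $f_1,\dots,f_m\in S^\bullet$ generating the ideal $S^\bullet A_1$. The ring $A_1$ lies in $\mathcal A_r$, because $x'\in A\subset A_1$. Add to the list the elements of $S$ of which the $f_i$ are derivatives. Differentiation does not lower $v$. So on a subsequence we may assume that $f_1\in S$ and that $\nu=v(f_1)$ is minimal among the $v(f_i)$.

If $\nu=\infty$ on a subsequence, then $S=\{0\}$ there. Otherwise we may assume that $\nu$ is everywhere finite, and we put $g_i=\varepsilon^{-\nu}f_i\in V^{\mathbb N}$. Since $f_i'\in S^\bullet$, we have $f_i'=\sum a_{ij}f_j$ with $a_{ij}\in A_1$. Hence $g_i'=\sum a_{ij}g_j$.

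It follows that $A_2=[A_1,g_1,\dots,g_m]$ lies in $\mathcal A_r$, and $S\subset\varepsilon^\nu A_2$. Inverting $g_1$ gives (P).

### 2.4 If $\mathcal A_{r-1}$ has (P), so does $\mathcal B_r$

Let $W=(W_0,W_1,\dots)$. For $P\in A\langle W\rangle$, write $P(w)=P(w,w',\dots)$. Put $\partial_j=\partial/\partial W_j$.

**Lemma 4.** *Let $A\in\mathcal A_{r-1}$ and $Q\in A\langle W\rangle$. Suppose that $\sigma=v(Q(w))>0$ and that $v(\partial_jQ(w))=0$ for some $j$. After passing to a subsequence, there are $A\subset A_1\in\mathcal A_{r-1}$ and $z\in A_1$ with $v(w-z)\ge\sigma$.*

*Proof.* For each $N$, the formula $Lc=\sum_j\overline{\partial_jQ(w)}\,c^{(j)}$ defines a nonzero linear differential operator on $K$. Its order is bounded independently of $N$. So on a subsequence the order has a fixed value $n$.

If $z\equiv w\pmod\varepsilon$, $k\ge1$ and $c\in K$, then
$$Q(z+\varepsilon^kc)\equiv Q(z)+\varepsilon^kLc\pmod{\varepsilon^{k+1}}.$$
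Since $L$ is surjective, successive corrections with $k=\sigma,\sigma+1,\dots$ give $z$ with $Q(z)=0$ and $v(w-z)\ge\sigma$.

Write $z=\bar z+\varepsilon h$ and adjoin $\bar z^\bullet$ to $A$. Then
$$0=Q(\bar z)+\varepsilon\sum_j\partial_jQ(\bar z)\,h^{(j)}+\varepsilon^2G(h),\qquad G\in A\langle W\rangle .$$
Enlarge $A$ by Lemma 1. We may then assume that $Q(\bar z)$ and all the $\partial_jQ(\bar z)$ with $j>n$ lie in $\varepsilon A$, and that $\partial_nQ(\bar z)$ is invertible. Put
$$A_1=[A,h,\dots,h^{(n-1)}],\qquad H=[A,h^\bullet].$$
The equation gives $h^{(n)}\in A_1+\varepsilon H$. Hence the ring $A_1+\varepsilon H$ contains $h$ and is closed under differentiation. So $H=A_1+\varepsilon H$.

Iterating this identity writes each element of $H$ as $\sum\varepsilon^jf_j$ with $f_j\in A_1$. Thus $A_1=H$. This ring is closed under differentiation, so it lies in $\mathcal A_{r-1}$, and it contains $z$. ∎

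Let $S\subset[A,w^\bullet]$ with $A\in\mathcal A_{r-1}$. Write $S=\mathcal S(w)$ with $\mathcal S\subset A\langle W\rangle$. Say that $(\mathcal S,w)$ has *order at most $d$* if $v(\partial^\alpha P(w))=0$ for some $P\in\mathcal S$ and some $|\alpha|\le d$. We use the following observation.

> $(*)$ Suppose $P\in\mathcal S$ has a coefficient equal to 1, and all its coefficients of degree $>d$ have positive valuation. Then $(\mathcal S,w)$ has order at most $d$ on a subsequence.

Indeed, each $\bar P_N$ is a nonzero polynomial of degree at most $d$, with monomials in a fixed finite set. Differentiating according to a monomial of top degree gives a nonzero element of $K$.

Dividing $\mathcal S$ by a common nowhere zero factor does not affect (P). By Lemma 2 and $(*)$, we may therefore assume that the order is at most $d$ for some $d$. We prove the conclusion of (P) by induction on $d$, for all $A$, $\mathcal S$ and $w$. If $d=0$, invert $P(w)$ by Lemma 1.

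Let $v(\partial^\alpha P(w))=0$ with $|\alpha|=d\ge1$. Write $\partial^\alpha=\partial_j\partial^\beta$, and put $Q=\partial^\beta P$ and $\sigma=v(Q(w))$. If $\sigma=0$ on a subsequence, the order is at most $d-1$. Otherwise apply Lemma 4. If $\sigma=\infty$ on a subsequence, then $w=z$ and $S\subset A_1$, so (P) for $\mathcal A_{r-1}$ applies.

There remains the case $0<\sigma<\infty$. Adjoin to $A_1$ the sequence $\varepsilon^\sigma$, whose derivative is zero. Write $w=z+\varepsilon^\sigma w_1$. Apply Lemma 2 to the series $R(z+\varepsilon^\sigma W)$, $R\in\mathcal S$, in which $W_i$ has been replaced by $z^{(i)}+\varepsilon^\sigma W_i$. This gives a coefficient $f$ and a family
$$\mathcal S_1=\{f^{-1}R(z+\varepsilon^\sigma W):R\in\mathcal S\}\subset A_2\langle W\rangle,\qquad A_2\in\mathcal A_{r-1}.$$
We have $S=f\,\mathcal S_1(w_1)$ and $[A,w^\bullet]\subset[A_2,w_1^\bullet]$.

The coefficient of $W^\alpha$ in $P(z+\varepsilon^\sigma W)$ has valuation $d\sigma$. So $v(f)\le d\sigma$. On a subsequence, one of two cases holds.

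* **$v(f)<d\sigma$.** All coefficients of degree $\ge d$ in $\mathcal S_1$ have positive valuation. By $(*)$, $(\mathcal S_1,w_1)$ has order at most $d-1$.
* **$v(f)=d\sigma$.** The derivative $\partial^\beta$ of $f^{-1}P(z+\varepsilon^\sigma W)$ takes at $w_1$ the value $f^{-1}\varepsilon^{(d-1)\sigma}Q(w)$, which has valuation $0$. Again the order is at most $d-1$.

This completes the induction on $d$. Sections 2.2–2.4 give (P) for $\mathcal B_0,\mathcal A_0,\mathcal B_1,\mathcal A_1,\dots$ in turn. Theorem D follows. ∎

## 3. Variations and a uniform Artin–Rees inequality

Return to the notation of §1. Let $K$ be the field of meromorphic germs at $t_0$, with derivation $\partial=d/dt$. Each $w\in\pi$ has a holonomy
$$P_w(t)=t+\sum_j\varepsilon^jM_j(w),\qquad M_j(w)\in K.$$
The formula $\rho(w)f=f\circ P_w$ defines a representation of $\pi$ on $V=K[[\varepsilon]]$.

Let $O$ be the normal subgroup of $\pi$ generated by all loops that can be deformed to $\gamma$ through loops in typical fibres. Analytic continuation of $P_w$ around a loop in $\Lambda$ gives $P_{\sigma w}$, where $\sigma$ is the corresponding monodromy automorphism of $\pi$. We have $\sigma(O)=O$. So for $w\in O$, the functional variation $P_{\sigma w}^{-1}\circ P_w$ is again the holonomy of an element of $O$.

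**Lemma 5** ([GI, Proposition 1 and Theorem 1]). *For all $w\in O$ we have $P_w\equiv t\pmod{\varepsilon^\mu}$. The map $M_\mu:O\to K$ is a homomorphism, invariant under conjugation by $\pi$ and under change of base point.*

*Proof.* Identical vanishing survives analytic continuation. A change of base point or transversal conjugates the holonomy by a map congruent to the identity modulo $\varepsilon$, and this preserves the leading term. Coefficients of $\varepsilon^\mu$ add under composition. ∎

Let $J\subset\mathbb Q\pi$ be the augmentation ideal. Let $\mathfrak a\subset J$ be the $\mathbb Q$-span of the elements $w-1$, $w\in O$. For $\xi\in J$ put
$$\Delta(\xi)=\rho(\xi)t=\sum_j\varepsilon^jM_j(\xi),$$
where $M_j$ is extended linearly. By Lemma 5, $v(\Delta(\xi))\ge\mu$ for all $\xi\in\mathfrak a$.

**Proposition 6.** *There is an integer $\ell\ge1$, depending only on the abstract pair $(\pi,O)$, such that for every deformation (1) and every $k\ge1$,*
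$$v(\Delta(\xi))\ge\mu+k-\ell\qquad\text{for all }\xi\in\mathfrak a\cap J^k .$$

*Proof.* Fix free generators $g_1,\dots,g_r$ of $\pi$. Write $P_{g_i}=t+\varepsilon u_i$ with $u_i\in V$. By Taylor's formula, $\rho(g_i)=\sum_m\varepsilon^mu_i^m\partial^m/m!$.

Replace $u_i$ by a differential indeterminate $Y_i$. Since $\pi$ is free, this defines a homomorphism from $\pi$ to the group $1+\varepsilon\mathcal D\partial$, where $\mathcal D=\mathbb Q\{Y\}[\partial][[\varepsilon]]$. Its linear extension maps $J^k$ into $\varepsilon^k\mathcal D\partial$. Applying such an operator to $t$ extracts its coefficient of $\partial$. So for $\xi\in J^k$,
$$\Delta(\xi)=\varepsilon^kP_{\xi,k}(u),$$
where $P_{\xi,k}\in\mathbb Q\{Y\}[[\varepsilon]]$ does not depend on the deformation.

Apply Theorem D to $\{P_{\xi,k}:k\ge1,\ \xi\in\mathfrak a\cap J^k\}$. Let the pairs $(\xi_i,k_i)$ index the resulting finite subset, and put $\ell=\max k_i$. Then
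$$v(\Delta(\xi))-k\ \ge\ \min_i\big(v(\Delta(\xi_i))-k_i\big)\ \ge\ \mu-\ell .\qquad∎$$

## 4. Proof of Theorem A

### 4.1 Growth

Call a germ *regular* if it has two properties:

* it continues analytically along all paths avoiding some finite set;
* near each point of that set and near $\infty$, each determination is a finite sum of terms $\tau^a(\log\tau)^kh(\tau)$, where $\tau$ is a local parameter, $a\in\mathbb Q$ and $h$ is holomorphic.

A nonzero quotient of regular germs is asymptotic in sectors to some $c\,\tau^a(\log\tau)^k$ with $c\ne0$. We call $a$ its *order* at the point.

Let $\Sigma\subset\mathbb C$ be a finite set containing the atypical values of $F$. Include also the values $t$ at which branch values of the projection of $F^{-1}(t)$ to the $x$-axis collide, escape to infinity or meet $x_0$. Put $\Lambda^\circ=\Lambda\setminus F^{-1}(\Sigma)$. Moving $t_0$ slightly, we may assume $t_0\notin\Sigma$.

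Moderate growth is due to Gavrilov [G]. We include a proof because we need the exponent.

**Lemma 7.** *For $w\in\pi$, the germs $\int_w\omega_I$ and $M_j(w)$ are regular. Fix a continuation to a small sector at a point of $\Sigma\cup\{\infty\}$. If $\eta_1,\dots,\eta_j$ have degree at most $n$, with $n\ge1$, then*
$$M_j(w)=O(|\tau|^{-Cnj}),$$
*where $C$ depends on neither the deformation nor $j$.*

*Proof.* The branch values $x_1,\dots,x_b$ and the constant $x_0$ are distinct Puiseux series in $\tau$. So their velocities $\dot x_i=dx_i/d\log\tau$ satisfy $|\dot x_i-\dot x_k|\le L|x_i-x_k|$ for a constant $L$.

Move $\log\tau$ along a segment at unit speed. Extend the velocities of the $x_i$ to a $2L$-Lipschitz vector field on the $x$-plane, by applying McShane's formula $\min_i(a_i+L|x-x_i|)$ to their real and imaginary parts. The flow carries the points $x_i$ along, and after time $T$ it is $e^{2LT}$-bi-Lipschitz.

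Any point $\tau$ of the sector is reached from a fixed point in time $|\log|\tau||+O(1)$. So $w$ is represented by a loop whose projection has length at most $|\tau|^{-C_0}$ and stays at distance at least $|\tau|^{C_0}$ from the branch values.

Since $F$ is monic in $y$, both $|x|$ and $|y|$ are bounded on this loop by a power of $1/|\tau|$. So is $1/|F_y|$, because the product of the values of $F_y$ over all sheets is a constant times the discriminant. This gives moderate growth of $\int_w\omega_I$.

Write $\sum\varepsilon^i\eta_i=A\,dx+B\,dy$. In the coordinates $(x,T)$ with $T=F$, equation (1) reads
$$\frac{dT}{dx}=\frac{BF_x-AF_y}{F_y+B}=\sum_{i\ge1}\varepsilon^iR_i .$$
Here $\partial_T=F_y^{-1}\partial_y$. Hence $\partial_T^kR_i$ is a polynomial of degree $O(ni+k)$ divided by $F_y^{i+2k}$. On our loops it is $O(|\tau|^{-C_1(ni+k)})$, for some $C_1\ge C_0$ independent of the deformation.

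Put $T=t+\sum\varepsilon^jm_j$, with $m_j=0$ at the initial point. Then
$$\frac{dm_j}{dx}=\sum_{k\ge0}\ \sum_{i+j_1+\dots+j_k=j}\frac{\partial_T^kR_i}{k!}\,m_{j_1}\cdots m_{j_k}.$$
Induction gives $m_j=O(|\tau|^{-C_1n(3j-1)})$, because
$$(ni+k)+1+n\big(3(j-i)-k\big)\le n(3j-1).$$
This proves the estimate for $M_j(w)$.

Finally, $\int\omega_I$ and $M_j$ are linear maps on $J/J^{m+1}$ for large $m$. This space is finite-dimensional, and its graded pieces are tensor powers of $H_1$. By the monodromy theorem, local monodromy on it is quasi-unipotent. Together with moderate growth, this gives regularity. ∎

### 4.2 Rational coefficients

**Lemma 8.** *Suppose $M_j$ vanishes on $\mathfrak a\cap J^{m+1}$. Then*
$$M_j(w)=\sum_{1\le|I|\le m}b_I\int_w\omega_I\qquad\text{for all }w\in O,\tag{2}$$
*with $b_I$ rational on $\Lambda$. If $j=\mu$ and the typical fibre is connected, the $b_I$ can be taken rational in $t$.*

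*Proof.* By Chen's theorem [C], the integrals $\int\omega_I$ with $1\le|I|\le m$ form a $K$-basis of $\operatorname{Hom}_{\mathbb Q}(J/J^{m+1},K)$. By hypothesis, $M_j|_{\mathfrak a}$ extends to an element of this space. So (2) holds with $b_I\in K$.

Choose a maximal set $\mathcal I$ of words of length at most $m$ whose integrals are $K$-linearly independent as functions on $O$. Then (2) has a unique solution supported on $\mathcal I$. Choose $|\mathcal I|$ loops $w_a\in O$ such that $\Theta=\det(\int_{w_a}\omega_I)$ is nonzero. Cramer's rule gives
$$b_I=\Theta^{-1}\sum_a\Theta_{Ia}\,M_j(w_a).\tag{3}$$
The loops $w_a$ and the regular germs $\Theta$, $\Theta_{Ia}$ do not depend on the deformation.

Continuing (2) around a loop in $\Lambda^\circ$ replaces $w$ by $\sigma w$. Since $\sigma(O)=O$, uniqueness shows that each $b_I$ is single-valued on $\Lambda^\circ$. By (3), it is meromorphic and has at most power growth at the punctures. So it is rational.

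Now let $j=\mu$ and let the fibre be connected. We claim that any identity (2) stays valid, with the same coefficients, when the base point is moved within the fibre.

Let $\mathrm{Ch}(\alpha)=1+\sum_IX_I\int_\alpha\omega_I$ be the Chen series of a path $\alpha$, truncated at degree $m$. It lies in the unipotent group $G$ of truncated group-like series. The subgroup $\mathrm{Ch}(\pi)$ is Zariski dense in $G$, since it spans the abelianization.

Write the right side of (2) as $\varphi(\mathrm{Ch}(w))$, with $\varphi$ linear. By Lemma 5, the polynomial function $g\mapsto\varphi(g^{-1}\mathrm{Ch}(w)g)$ is constant on $\mathrm{Ch}(\pi)$, hence on $G$. Taking $g=\mathrm{Ch}(\alpha)$, for a path $\alpha$ to the new base point, proves the claim.

We can therefore continue (2) around any loop in $\mathbb C\setminus\Sigma$ and then move the base point back. Uniqueness shows that $b_I$ is single-valued in $t$. ∎

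By Proposition 6, $M_j$ vanishes on $\mathfrak a\cap J^{m+1}$ for $m=\ell+j-\mu$. Lemma 8 gives the formula of Theorem A and assertion 1.

For assertion 2, note that
$$\dim_{\mathbb Q}M_\mu(\mathfrak a)\le\dim J/J^{\ell+1}=r+\dots+r^\ell .$$
Each determination of $M_\mu$ at $t_0$ belongs to a loop on one of the $c$ components. Those belonging to a fixed component are carried into $M_\mu(\mathfrak a)$ by a single analytic continuation. So all determinations span a space of dimension at most $c(r+\dots+r^\ell)$. They have moderate growth, so the Wronskian equation of this space is Fuchsian.

### 4.3 Dependence on the degree alone

For assertion 3, note that $c\le\deg F$. So it suffices to show that real ovals of polynomials of degree at most $d$ give finitely many pairs $(\pi,O)$ up to isomorphism.

A morphism of complex varieties is a locally trivial topological fibration over a dense Zariski open subset of its target [V]. Apply this twice and use Noetherian induction. This partitions the nonconstant polynomials of degree at most $d$ into finitely many varieties $T$. Each carries a Zariski open set $U\subset T\times\mathbb C$ such that both maps
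$$\mathcal X=\{(F,p):(F,F(p))\in U\}\longrightarrow U\longrightarrow T$$
are surjective locally trivial fibrations, the first with smooth fibres.

The pair $(\pi,O)$ is determined by $\gamma$ and the fibration $\mathcal X_F\to U_F$, since omitting finitely many typical values does not change $O$. Along a path in $T$ these fibrations form a trivial family. So $(\pi,O)$ is constant when $(F,t,\gamma)$ varies continuously with $(F,t)\in U$.

By Hardt's triviality theorem [H], the real points of $U$ split into finitely many connected semialgebraic sets, over each of which the real curves $\{F=t\}$ form a trivial family. Each such set contributes finitely many families of ovals. Every oval in a typical fibre can be moved to a nearby level $t\in U_F$. This proves assertion 3 and completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

The next lemma is the argument of Petrov and Khovanskii (see [BD]), in the form we need.

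**Lemma 9.** *Let $f_1,\dots,f_m$ be regular germs continued along a real interval $E$, passing above singular points. There is a constant $C$ with the following property. If $g=\sum p_if_i\not\equiv0$, where the $p_i$ are polynomials of degree at most $D$, then the positive orders of $g$ at points of $E$ have sum at most $C(D+1)$.*

*Proof.* First we reduce to real singular points. The map $t\mapsto(t-\operatorname{Re}s)^2$ sends a given nonreal point $s$ into $\mathbb R$, preserves $\mathbb R$, and has a real critical value. Composing such maps gives a nonconstant real polynomial $q$, with real critical values, that sends all singular points into $\mathbb R$.

Cut $E$ at the singular points and at the critical points of $q$. On each piece use $q(t)$ as the variable, and write $p_i(t)=\sum_{k<\deg q}t^kp_{ik}(q(t))$. The functions $t^kf_i(t)$ are regular in the new variable, with only real singular points. Orders change by bounded factors. By adding the functions $\sqrt{-1}f_i$ to the list, we may also assume that the polynomials are real.

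Let $\mathcal F$ be the field of quotients of regular functions on the upper half-plane $\mathbb H$ having only real singular points. A nonzero element of $\mathcal F$ has nonzero order at only finitely many points of $\mathbb H\cup\mathbb R$. We prove the bound on all of $\mathbb H\cup\mathbb R$, for $f_i\in\mathcal F$ and real $p_i$, by induction on $m$. Dividing by $f_m$, we may assume $f_m=1$. The case $m=1$ is clear.

Remove from $\mathbb R$ the singular points and the poles of the $f_i$. On each remaining interval,
$$\operatorname{Im}g=\sum_{i<m}p_i\operatorname{Im}f_i ,$$
and each $\operatorname{Im}f_i$ extends by Schwarz reflection to an element of $\mathcal F$. By induction, $\operatorname{Im}g$ either vanishes identically on the interval or has $O(D+1)$ zeros there. In both cases, the increments of $\arg g$ over the pieces between the real zeros of $g$ have sum $O(D+1)$.

Apply the argument principle to a large half-disc, indented at the removed points and at the real zeros of $g$. In the limit, an indentation at $t$ contributes $-\pi\operatorname{ord}_tg$, and the large arc contributes at most $\pi D+O(1)$. Hence
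$$2\sum_{t\in\mathbb H}\operatorname{ord}_tg+\sum_{t\in\mathbb R}\operatorname{ord}_tg\le O(D+1).$$
The negative terms have bounded sum, since $\operatorname{ord}_tg\ge\min_i\operatorname{ord}_tf_i$. ∎

To prove Theorem B, use (2) and (3) with $j=\mu$ and $m=\ell$. Because $\ell$ is fixed, the words, the loops $w_a$ and the determinants in (3) are the same for all deformations.

Cut $\Lambda^\circ$ along finitely many segments and rays to make it simply connected. A branch of $\Theta$ has finitely many zeros on the cut domain, including its edges. So the poles of $b_I$ in $\Lambda^\circ$ lie in a fixed finite set and have bounded order. By Lemma 7, the poles at the punctures, including infinity, have order $O(n\mu)$.

Hence there are a fixed nonzero polynomial $h(t)$ and an integer $e=O(n\mu)$ such that each $h^eb_I$ is a polynomial of degree $O(n\mu)$ in the coordinate $y$ on $\Lambda$. Using $F(x_0,y)=t$, we obtain
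$$h(t)^eM_\mu(t)=\sum_{I\in\mathcal I}\ \sum_{k<\deg_yF}p_{Ik}(t)\;y(t)^k\!\int_{\gamma(t)}\omega_I,\qquad\deg p_{Ik}=O(n\mu).$$
The germs $y(t)^k\int_{\gamma(t)}\omega_I$ form a fixed finite list of regular germs. Since $M_\mu$ is analytic on $E$, Lemma 9 bounds its zeros by $Cn\mu$. ∎

## 6. Proof of Theorem C

Let $F=(x^2-1)(y^2-1)$. By [MNOP2, Lemma 2.1], $\pi$ is free on $\gamma,\delta_0,\dots,\delta_3$, and the monodromy is generated by two automorphisms. With $\delta=\delta_0\delta_1\delta_2\delta_3$, they are
$$\sigma_1:\ \gamma\mapsto\gamma,\quad\delta_i\mapsto\gamma\delta_i,$$
$$\sigma_0:\ \gamma\mapsto\delta\gamma,\quad\delta_i\mapsto(\delta_0\cdots\delta_{i-1})\,\delta_i\,(\delta_0\cdots\delta_{i-1})^{-1}.$$

**The orbit.** Put $a=\delta_1\delta_2$, $b=\delta_2$ and $c=\delta_2\delta_3$. Then $\gamma,\delta,a,b,c$ is a free basis of $\pi$. With $[g,h]=g^{-1}h^{-1}gh$, put
$$w_m=[a,\,b^mcb^{-m}],\qquad m\in\mathbb Z .$$
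The automorphism $\sigma=(\delta_0\delta_1)^{-1}\sigma_0(\cdot)(\delta_0\delta_1)$ fixes $a$ and $b$, and sends $c$ to $bcb^{-1}$. It sends $\gamma$ to a conjugate of $\delta\gamma$. Direct substitution gives
$$\sigma(\delta)=b\,(a^{-1}\delta a)\,w_0\,b^{-1},\qquad\sigma(w_m)=w_{m+1}.$$
Also, $\sigma_1$ preserves every normal subgroup containing $\gamma$. It follows that $O$ is normally generated by $\gamma$, $\delta$ and the $w_m$.

**$M_\mu(w_m)$ is an affine function of $m$.** Write
$$\rho(a)=\exp A,\qquad\rho(b)=\exp B,\qquad\rho(c)=\exp C,$$
with vector fields $A,B,C\in\varepsilon V\partial$. We may assume $A\neq0$ and $C\ne0$, since otherwise all $M_\mu(w_m)$ vanish.

Write $A=\varepsilon^kD$, where $D$ is a unit of $V$ times $\partial$. Write $B=\beta D$ and $(\operatorname{ad}B)^jC=c_jD$. Then $v(\beta)\ge1$ and $c_{j+1}=\beta Dc_j-c_jD\beta$. So $v(c_j)\ge v(c_0)+j$, and
$$Dc_{j+1}=\beta D^2c_j-c_jD^2\beta.\tag{4}$$

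By the Campbell–Hausdorff formula, $\log\rho(w_m)$ equals
$$[A,\,e^{m\operatorname{ad}B}C]=\varepsilon^k\sum_{j\ge0}\frac{m^j}{j!}(Dc_j)\,D\tag{5}$$
plus iterated brackets containing (5). These brackets have strictly larger valuation. By Lemma 5, (5) has valuation at least $\mu$ for every $m\in\mathbb Z$. Each of its $\varepsilon$-coefficients is a polynomial in $m$. So, with $\nu=\mu-k$, we have $v(Dc_j)\ge\nu$ for all $j$.

Equation (4) with $j=0$ now gives $v(c_0D^2\beta)\ge\nu$. For $j\ge1$, both terms on the right of (4) therefore have valuation at least $\nu+1$. So only the terms $j=0,1$ of (5) contribute to the coefficient of $\varepsilon^\mu$. Hence $M_\mu(w_m)=p+mq$ for some $p,q\in K$.

**Conclusion.** Let $e_\gamma$ and $e_\delta$ be the exponent sums of $\gamma$ and $\delta$. Consider the Magnus homomorphism to noncommutative power series given by
$$\gamma,\delta\mapsto1,\qquad a\mapsto1+X,\qquad b\mapsto1+Y,\qquad c\mapsto1+Z .$$
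Let $e_2$ and $e_3$ be the coefficients of $XZ$ and $XYZ$. Then $e_2(w_m)=1$ and $e_3(w_m)=m$.

Every element of $O$ maps to $1+\lambda(XZ-ZX)$ plus terms of degree at least 3. So $e_2$ and $e_3$ are additive on $O$. They are also invariant under conjugation by $\pi$, because the commutator of a linear form with $XZ-ZX$ contains no term $XYZ$. Comparing values on the normal generators of $O$, we get
$$M_\mu=M_\mu(\gamma)\,e_\gamma+M_\mu(\delta)\,e_\delta+p\,e_2+q\,e_3\qquad\text{on }O .$$
The right side, extended linearly, vanishes on $J^4$. Lemma 8 with $m=3$ shows that $M_\mu$ has length at most 3.

Length 3 is attained in [MNOP2, Theorem 1.6], by the deformation $dF+\varepsilon\eta=0$ with the polynomial form
$$\eta=(F^2+2F)\frac{dx}{x+1}+F\frac{dy}{y-1}+(F^2+F)\frac{dx}{x-1}.\qquad∎$$

A remark in [MNOP2, §3.2] states, with the computations omitted, that length 4 can be reached in this example. Theorem C shows that it cannot.
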